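\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathbf{\Gamma}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{A complete system of analytic invariants for the $1:-1$ resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify analytic Hamiltonians in $\C^4$ with a non-degenerate, non-semisimple $1:-1$ resonance up to local analytic symplectic changes of coordinates. The invariants are the formal normal form and a sequence of Stokes series attached to the complex separatrices. These series vanish if and only if the Hamiltonian is integrable. We also prove that a real analytic Hamiltonian with this resonance is integrable whenever its normal form converges.
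\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H$ be an analytic function near the origin of $\C^4$, and let $X_H=(\partial_{\mathbf p}H,-\partial_{\mathbf q}H)$ be its Hamiltonian vector field for the form $\Omega=d\mathbf q\wedge d\mathbf p$. Suppose that the origin is an equilibrium in $1:-1$ resonance: the linear part of $X_H$ has double eigenvalues $\pm i$ and is not diagonalizable. Two such Hamiltonians are \emph{conjugate} if $\tilde H\circ\Psi=H$ for an analytic symplectic germ $\Psi$ fixing the origin. This paper determines when that happens.

The resonance is the critical case of the Hamiltonian--Hopf bifurcation, and its formal classification is due to Sokol'ski\u{\i} \cite{So}. Gaiv\~ao \cite{G} constructed complex stable and unstable manifolds of the equilibrium and extracted two analytic invariants $\mathcal K$ and $\mathcal J$ from their splitting. They vanish for integrable Hamiltonians, and generically $\mathcal K\ne0$. A Stokes constant of this kind governs the splitting of separatrices in unfoldings of the resonance; see \cite{GG} and the recent theorem of Baldom\'a, Mart\'in and Scarcella \cite{BMS}. These works do not give a sufficient condition for conjugacy or for integrability.

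We show that $\mathcal K$ and $\mathcal J$ are the first coefficients obtained from a sequence of formal series $S_n$, $n\neq0$, in two variables. Our main result, Theorem \ref{T:class}, says that \emph{the normal form and the $S_n$ are a complete system of invariants}. The only hypothesis is the non-degeneracy condition of \cite{G}. Moreover, $H$ is integrable exactly when all the $S_n$ vanish, and a real $H$ with a convergent normal form is integrable. We do not describe which sequences $(S_n)$ occur.

The model for such a classification is the \'Ecalle--Voronin theorem \cite{Ec,Vo}. Sectorial classifications in higher dimension include \cite{MR,Bi,CS}; they do not cover the present resonance. Closer to our setting are the invariants of parabolic points in $\C^2$ found by Gelfreich and Naudot \cite{GN}, and the resurgent analysis of separatrices in \cite{GS,OSS}, to which our definition of the $S_n$ is indebted. At non-resonant equilibria, generic divergence of the normal form follows from the work of P\'erez-Marco \cite{PM} and Krikorian \cite{Kr}.

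The difficulty is that the $S_n$ are only formal series, and only see the separatrices. Away from the separatrices, the averaged motion is given by elliptic functions. Along a non-real period there are no small divisors, so $H$ has exact action-angle charts on complex cylinders. Comparable charts appear in Glutsyuk's study of unfoldings \cite{Gl}. We match these charts with the separatrices by Lazutkin's method, as in \cite{Ge}. For two Hamiltonians with the same $S_n$, the transition maps then differ by a flat function. The relations between different periods show that the jumps of this function are much smaller than the function itself, and an argument of Carleman type forces it to vanish.

Section \ref{S:pre} fixes notation and Section \ref{S:main} states the results. The Stokes series are constructed in Section \ref{S:asy} and the charts in Section \ref{S:charts}. Section \ref{S:rig} compares two systems of charts. Sections \ref{S:proof} and \ref{S:nf} complete the proofs.

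\section{Preliminaries}\label{S:pre}

Put
\[
I=q_1p_2-q_2p_1,\qquad I_2=\tfrac12(q_1^2+q_2^2),\qquad I_3=\tfrac12(p_1^2+p_2^2).
\]
The flow $\mathcal R_\varphi$ of $I$ rotates $\mathbf q$ and $\mathbf p$ by the angle $\varphi$. Give $q_i$ weight $2$ and $p_i$ weight $1$. As in \cite[\S2]{G}, we take all Hamiltonians in the form
\begin{equation}\label{H}
H=I+I_2+\eta I_3^2+(\text{terms of weight}\ge5),\qquad\eta\ne0,
\end{equation}
and we fix $\kappa$ with $\kappa^2=-2/\eta$. By \cite{So} there is a formal symplectic map $\hat\Phi$ with
\[
H\circ\hat\Phi=H^\sharp=I+K^\sharp,\qquad K^\sharp=I_2+\eta I_3^2+\sum_{3l+2k\ge5}a_{lk}I^lI_3^k,
\]
and the \emph{normal form} $H^\sharp$ is unique. We call any such $\hat\Phi$ a \emph{normalizing map}. Its linear part is symplectic and commutes with $X_I$ and $X_{I_2}$, so it is a rotation composed with a map $(\mathbf q,\mathbf p)\mapsto(\mathbf q,\mathbf p+c\mathbf q)$.

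\subsection{A chart for the normal form}
We use coordinates $z=(\varphi,\tau,h,E)$, with $\varphi\in\mathbb T_b=\{\varphi\in\C/2\pi\mathbb Z:|\im\varphi|<b\}$ and $b$ as large as needed. Set
\[
s=\tau-\varphi,\qquad\D=\partial_\varphi+\partial_\tau,\qquad\Omega_0=d\varphi\wedge dh+ds\wedge dE.
\]
Then $\D$ is the Hamiltonian field of $h$. The time-one map of a function $f(h,E)$ is the \emph{shear}
\[
G_f:(\varphi,s,h,E)\mapsto(\varphi+\partial_hf,\ s+\partial_Ef,\ h,\ E).
\]

Let $K=I_2+\eta I_3^2+(\text{weight}\ge5)$ be a rotation-invariant formal series. Write $\mathbf p=r(\cos\theta,\sin\theta)$ and $R=\mathbf q\cdot\mathbf p/r$. Then $\Omega=-d\lambda$, where $\lambda=-\mathbf q\cdot d\mathbf p=I\,d\theta-R\,dr$. The equation $K=E$ has a solution $R=\kappa^{-1}r^2(1+\cdots)$, the bracket being a power series in $r$, $I/r^3$, $E/r^4$. Suppose that $R\,dr$ has no residue. This holds for $K^\sharp$ and its truncations, for which $R$ is even in $r$. Integrating term by term, put
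\[
\mathcal S=I\theta-\int R\,dr,\qquad\varphi=\partial_I\mathcal S,\qquad\tau=\partial_E\mathcal S=\kappa r^{-1}(1+\cdots),\qquad h=I+E.
\]
Inverting these relations gives a map $Z_K$ with $Z_K^*\Omega=\Omega_0$, $K\circ Z_K=E$ and $(I+K)\circ Z_K=h$. It has the form
\begin{equation}\label{Z}
Z_K=\operatorname{diag}(\tau^{-2},\tau^{-2},\tau^{-1},\tau^{-1})\,\mathcal R_\varphi\,\zeta(\tau^{-1},h\tau^3,E\tau^4),
\end{equation}
where $\zeta$ is a power series, convergent if $K$ is. We write $\hat Z=Z_{K^\sharp}$ and
\[
\hat\G=\hat\Phi\circ\hat Z=\sum_{j,k\ge0}h^jE^k\hat\G_{jk}(\varphi,\tau).
\]
This series has the form \eqref{Z}, with $\mathcal R_\varphi\zeta$ replaced by a power series whose coefficients are trigonometric polynomials in $\varphi$. The term $\hat\G_{00}$ is a formal separatrix in the sense of \cite{G}.

\subsection{Results used}
Let $D^-_r=\{\tau:|\arg(\tau+r)|>\pi/8\}$ and $D_r^+=-D_r^-$.

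\smallskip
\noindent\textbf{Separatrices} \cite[\S3]{G}. For large $r$, the equation
\begin{equation}\label{PDE}
\D\G=X_H(\G)
\end{equation}
has unique analytic solutions $\G_{00}^\pm\sim\hat\G_{00}$ on $\mathbb T_b\times D_r^\pm$. Their variational equations have symplectic fundamental matrices $\mathbf U^\pm=O(\tau^3)$, with third column $\partial_\varphi\G^\pm_{00}$. There are $\Theta^\pm\in\C^4$ such that
\begin{equation}\label{split}
\G_{00}^+-\G_{00}^-=e^{\pm is}\mathbf U^-\Theta^\pm+O(e^{-3|\im\tau|/2})\qquad\text{as }\im\tau\to\pm\infty.
\end{equation}
The invariants of \cite{G} are $\mathcal K=\Theta_1^+\Theta_1^-$ and $\mathcal J=\Omega(\Theta^+,\Theta^-)$.

\smallskip
\noindent\textbf{Zung's theorem} \cite{Zu}. Call $H$ \emph{integrable} if it has an analytic first integral $F$ with $dH\wedge dF\not\equiv0$. An integrable $H$ is conjugate to a rotation-invariant Hamiltonian of the form \eqref{H}.

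\smallskip
\noindent\textbf{Gabrielov's theorem} \cite[Theorem 5.5]{Ga}, see also \cite{BCR}. Let $\phi:(\C^m,0)\to(\mathcal X,0)$ be analytic, with $\mathcal X$ reduced and irreducible, and of generic rank $\dim\mathcal X$. If $g$ is a formal function on $\mathcal X$ and $g\circ\phi$ converges, then $g$ converges.

\smallskip
We also use the Borel--Ritt, Cauchy--Heine and Phragm\'en--Lindel\"of theorems; see \cite{LR}.

\section{Main results}\label{S:main}

\subsection{Parameterizations and Stokes maps}
Fix a normalizing map $\hat\Phi$.

\begin{proposition}\label{P:par}
Equation \eqref{PDE} has unique solutions $\G^\pm=\sum h^jE^k\G^\pm_{jk}$, formal in $(h,E)$, whose coefficients are analytic on $\mathbb T_b\times D_r^\pm$ and satisfy $\G^\pm_{jk}\sim\hat\G_{jk}$. Moreover $H\circ\G^\pm=h$ and $(\G^\pm)^*\Omega=\Omega_0$.
\end{proposition}

Let $\G_N^\pm$ be the part of $\G^\pm$ of degree at most $N$ in $(h,E)$, and put $y=|\im\tau|$.

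\begin{theorem}[Stokes maps]\label{T:stokes}
For $\operatorname{Re}\tau$ bounded, $y$ large and $|h|+|E|<y^{-5}$, the map $\sigma_N=(\G_N^-)^{-1}\circ\G_N^+$ has a branch close to the identity. There are vectors $\sigma_{njk}$, independent of $N$, such that as $\im\tau\to\mp\infty$,
\begin{equation}\label{sig}
\sigma_N(z)=z+\sum_{\substack{\pm n\ge1\\|n|+j+k\le N}}\sigma_{njk}h^jE^ke^{-ins}+O\big(y^{a_N}(|h|+|E|+e^{-y})^{N+1}\big).
\end{equation}
The two formal maps so defined preserve $h$ and $\Omega_0$. They are determined by their $E$-components $E+\sum_{\pm n\ge1}S_n(h,E)e^{-ins}$.

An analytic symplectic change of coordinates leaves the $S_n$ unchanged. A change of normalizing map replaces $(S_n)$ by $(w^nS_n)$ for a unit $w\in\C[[h,E]]$, and every unit occurs. Finally,
\begin{equation}\label{KJ}
\mathcal K=(S_1S_{-1})(0,0),\qquad\mathcal J=i\,\partial_E(S_1S_{-1})(0,0).
\end{equation}
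\end{theorem}

We call the two formal maps the \emph{Stokes maps} of $H$, and the $S_n\in\C[[h,E]]$ its \emph{Stokes series}.

\subsection{Analytic invariants}

\begin{theorem}[Classification]\label{T:class}
Two Hamiltonians $H$ and $\tilde H$ of the form \eqref{H} are conjugate if and only if $H^\sharp=\tilde H^\sharp$ and there is a unit $w\in\C[[h,E]]$ such that
\[
\tilde S_n=w^nS_n\qquad\text{for all }n\ne0.
\]
\end{theorem}

\begin{theorem}[Integrability]\label{T:int}
$H$ is integrable if and only if $S_n=0$ for all $n\ne0$.
\end{theorem}

\begin{theorem}[Normal form]\label{T:nf}
Suppose that $H$ is not integrable, and let $n\ge1$ be least with $(S_n,S_{-n})\ne(0,0)$. If $S_nS_{-n}\ne0$, then the series $H^\sharp$ diverges. In particular:
\begin{enumerate}
\item if $\mathcal K\ne0$ or $\mathcal J\ne0$, then $H^\sharp$ diverges;
\item if $H$ is real analytic and $H^\sharp$ converges, then $H$ is integrable and conjugate to $H^\sharp$.
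\end{enumerate}
\end{theorem}

\subsection{Example}
Let $H_0=I+I_2+\eta I_3^2$ and $H=H_0+(p_1+ip_2)^n$, with $n\ge5$. The normalization of $H$ only involves the harmonics $e^{imn\varphi}$, $m\ge1$, of the rotation. Hence $H^\sharp=H_0$, and $\hat\Phi$ can be chosen to commute with $\mathcal R_{2\pi/n}$. It follows that $S_m=0$ unless $n$ divides $m$.

The series $\hat I=I\circ\hat\Phi^{-1}$ generates the semisimple part of $X_H$, so it converges if $H$ is integrable. On the separatrix $\mathcal R_\varphi(\kappa\tau^{-2},0,\kappa\tau^{-1},0)$ of $H_0$, its $n$-th harmonic is $e^{in\varphi}g(\tau)$, where $g'+ing=in\kappa^n\tau^{-n}$. This series $g$ diverges. So $H$ is not integrable, although it shares with $H_0$ its normal form, $\mathcal K$, $\mathcal J$ and all $S_m$ with $|m|<n$.

Thus finitely many Stokes series do not suffice in Theorems \ref{T:class} and \ref{T:int}, and reality is needed in Theorem \ref{T:nf}(2).

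\section{Asymptotic series}\label{S:asy}

\begin{lemma}\label{L:gauge}
Let $K=I_2+\eta I_3^2+(\text{weight}\ge5)$ be rotation-invariant, and let $\hat C$ be a formal symplectic map with $(I+K)\circ\hat C=H^\sharp$. Then $Z_K$ is defined, and $\hat C\circ\hat Z=Z_K\circ G_f$ for some $f\in\C[[h,E]]$. Every $f$ occurs for some $\hat C$.
\end{lemma}

\begin{proof}
The semisimple part of both vector fields is $X_I$. So $\hat C$ preserves $I$, commutes with rotations, and satisfies $K\circ\hat C=K^\sharp$. In particular it is odd. Given the form of its linear part, it reads $(\theta,r,I,E)\mapsto(\theta+\alpha,r\beta,I,E)$, where $\alpha,\beta$ are power series in $r,I/r^3,E/r^4$ and $\beta(0)=1$.

Write $\hat C^*\lambda=\lambda+d\chi$, with $\chi$ a rotation-invariant power series. Restrict this identity to fixed $(I,E)$. Residues are invariant under $r\mapsto r\beta$, so the form $R\,dr$ of $K$ has no residue. Also $f=\mathcal S_K\circ\hat C-\mathcal S_{K^\sharp}-\chi$ does not depend on $(\theta,r)$. Since $d\mathcal S=\lambda+\varphi\,dI+\tau\,dE$, the map $\hat C$ shifts $(\varphi,\tau)$ by the gradient of $f(I,E)$. This shift is $G_f$.

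Composing $\hat C$ with the time-one map of $g(H^\sharp,K^\sharp)$ adds $g$ to $f$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:par}]
For $(j,k)\neq(0,0)$, the coefficient $\G^\pm_{jk}$ solves the variational equation along $\G_{00}^\pm$, with a right-hand side determined by earlier coefficients. Subtracting a long partial sum of $\hat\G_{jk}$ leaves a right-hand side $g=O(\tau^{-m})$, with $m$ as large as we wish. The resulting equation is solved by
\[
\mathbf U^\pm(\varphi,\tau)\int_{\pm\infty}^0\big((\mathbf U^\pm)^{-1}g\big)(\varphi+t,\tau+t)\,dt=O(\tau^{7-m}).
\]
A $\D$-invariant function that tends to zero along the horizontal half-lines in $D_r^\pm$ vanishes. This gives uniqueness and independence of $m$. It also gives the last two identities, since their defects are $\D$-invariant and asymptotic to zero.
\end{proof}

By \eqref{Z}, where $\tau^{-1}$, $h\tau^3$ and $E\tau^4$ are small, the first and second derivatives of $\G_N^\pm$ are bounded by a fixed power of $|\tau|$, and its Jacobian is close to $1$. Moreover,
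\begin{equation}\label{res}
\D\G_N^\pm-X_H(\G_N^\pm)=O\big((|h\tau^3|+|E\tau^4|)^{N+1}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:stokes}]
We treat $\im\tau\to-\infty$. Put $\varrho=|h|+|E|+e^{-y}$, and let $a$ denote exponents depending on $N$. The difference $\G_N^+-\G_N^-$ is $O(y^{-k})$ for all $k$. By \eqref{split} it is also $O(y^a\varrho)$. The inverse function theorem gives $\sigma_N=\id+g$, where $g$ obeys the same two bounds. Applying $\D$ to $\G_N^+=\G_N^-\circ\sigma_N$ and using \eqref{res}, we get $\D g=O(y^a\varrho^{N+1})$.

Let $g_{njk}(\tau)$ be the coefficient of $e^{in\varphi}h^jE^k$ in $g$, where $m=N+1-j-k\ge1$. Cauchy's estimate on $|h|=|E|=e^{-y}$ gives
\[
(\partial_\tau+in)g_{njk}=O(y^ae^{-my-b|n|}).
\]
Integrate the equation for $e^{in\tau}g_{njk}$ from $-i\infty$ if $n<m$, and from a fixed point if $n\ge m$. This yields
\[
g_{njk}=\sigma_{njk}e^{-in\tau}+O(y^{a+1}e^{-my-b|n|}),
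\]
where the first term is absent for $n\ge m$. It is also absent for $n\le0$, because $g\to0$. Summing on a narrower strip in $\varphi$ and adding the Taylor remainder in $(h,E)$ gives \eqref{sig}.

A polynomial of degree at most $N$ in $(h,E,e^{-is})$ which is $O(y^a\varrho^{N+1})$ vanishes. So the coefficients in \eqref{sig} are unaffected if $\G_N^\pm$ is altered by $O(y^a(|h|+|E|)^{N+1})$. Hence they do not depend on $N$, and they are unchanged when $\G^\pm$ is replaced by $\Psi\circ\G^\pm$. By Lemma \ref{L:gauge}, a change of normalizing map replaces $\G^\pm$ by $\G^\pm\circ G_f$, with $f$ arbitrary. This conjugates the Stokes maps by $G_f$ and multiplies $S_n$ by $e^{-in\partial_Ef}$.

The Stokes maps preserve $h$ and $\Omega_0$, by Proposition \ref{P:par} and Cauchy estimates in \eqref{sig}. If two such maps have the same $E$-component, their quotient is symplectic and preserves $h$ and $E$. So it commutes with translations in $s$. Its displacement has no term independent of $s$, so it is the identity.

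The first harmonics of the two Stokes maps are the Hamiltonian fields of $W^-=-iS_1e^{-is}$ and $W^+=iS_{-1}e^{is}$. Comparing with \eqref{split}, we get $\Theta_1^\mp=S_{\pm1}(0,0)$ and $\mathcal J=\Omega_0(X_{W^+},X_{W^-})$ at $h=E=0$. This is \eqref{KJ}.
\end{proof}

\section{Sectorial charts}\label{S:charts}

From now on $h=\e^3$, and estimates are uniform as $\e\to0$. We write $O^*(Q)$ for a quantity which is $O(|\e|^{-a}Q)$ for some $a$, and $o^*(Q)$ for one which is $O(|\e|^kQ)$ for every $k$. A function is \emph{flat} if it is $o^*(1)$. For quantities depending on $N$, the sign $\approx$ means that the difference is $O(|\e|^{k_N})$ with $k_N\to\infty$. Constructions are made on slightly larger domains than stated, so that Cauchy estimates apply.

\subsection{Periods}
Let $Z_N$ be the chart of the truncation of $K^\sharp$ at degree $N$. Let $\Phi_N$ be an analytic symplectic germ with the same $N$-jet as $\hat\Phi$, and put $\Z_N=\Phi_N\circ Z_N$.

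\begin{lemma}\label{L:per}
There is a hexagonal lattice $\Lambda$ with the following properties. For $\e\tau$ in a compact subset of $\C\setminus\Lambda$, the map $(\e^{-2}\mathbf q,\e^{-1}\mathbf p)\circ Z_N$ continues to an analytic function of $(\varphi,\e\tau,\e,E/\e^4)$ near $\e=E/\e^4=0$. There are functions $a_N^\gamma(h,E)$, additive in $\gamma\in\Lambda$, with $\e^{-3}a_N^\gamma$ analytic in $(\e,E/\e^4)$ and
\[
Z_N\circ G_{a_N^\gamma}=Z_N.
\]
For $|E|<|h|^2$, this shear moves $\varphi$ by $O(1)$ and $\tau$ by $\gamma/\e+O(1)$.
\end{lemma}

\begin{proof}
By \eqref{Z}, the rescaled map is analytic for $t=\e\tau$ in a small annulus around $0$. As a function of $t$ it solves a differential equation which is polynomial in $\e$. At $\e=0$ the Hamiltonian is $I_2+\eta I_3^2$, with $I=1$ and energy $\nu=E/\e^4$. Then $\wp=-\eta I_3$ satisfies
\begin{equation}\label{wp}
\dot\wp^2=4\wp^3-4\eta\nu\wp-\eta^2,\qquad\ddot{\mathbf p}=2\wp\,\mathbf p.
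\end{equation}
Let $\Lambda$ be the period lattice for $\nu=0$. The second equation is linear, so this solution continues along every path in $\C\setminus\Lambda$.

The quantities $I$, $I_2$, $I_3$, $\mathbf q\cdot\mathbf p$ are $\Lambda$-periodic. As $I\ne0$, they determine $(\mathbf q,\mathbf p)$ up to a complex rotation. Thus translation of $t$ by $\gamma$, combined with a rotation, is a period of the joint flow of the two integrals. By the implicit function theorem this period persists analytically for small $(\e,\nu)$. The solution is single-valued around $0$, hence around every lattice point. Let $a_N^\gamma$ be the integral of $\lambda$ over the corresponding cycle, with the cycles chosen additively. The gradient of this action is the period.
\end{proof}

The Taylor series in $\e$ of these objects stabilize as $N\to\infty$. The limits $\hat a^\gamma$ depend only on $H^\sharp$, and we put $\hat\pi^\gamma=\partial_E\hat a^\gamma$. If $H^\sharp$ converges, the lemma applies to it directly, so the $\hat\pi^\gamma$ converge.

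\subsection{Exact charts}
Let $\omega_j=e^{i\pi j/3}\omega_0$, $j\in\mathbb Z/6$, be the shortest vectors of $\Lambda$. Then $\omega_{j-1}+\omega_{j+1}=\omega_j$. Put $y_j=\im(\omega_j/\e)$ and
\[
\Sigma_j'=\{\e\text{ small}:|\arg(\omega_j/\e)-\pi/2|<2\pi/5\}.
\]
The \emph{left strip} of index $j$ is given by $\e\tau\in\mathbb R\omega_j+(0.01,0.99)\,\omega_{j+1}$. The \emph{right strip} is its translate by $-\omega_{j+1}/\e$.

\begin{proposition}\label{P:charts}
For $\e\in\Sigma'_j$ and $|E|<|h|^2$, there are analytic maps $\Y_j^-$ and $\Y_j^+$, on the left and right strips respectively, with
\[
(\Y_j^\pm)^*\Omega=\Omega_0,\qquad H\circ\Y_j^\pm=h,\qquad\Y_j^\pm\approx\Z_N\ \text{ for bounded }\e\tau.
\]
There are analytic functions $a_j^\gamma\approx a_N^\gamma$, additive in $\gamma$, whose shears $P_j^\gamma=G_{a_j^\gamma}$ satisfy
\begin{equation}\label{per}
\Y_j^\pm\circ P_j^{\omega_j}=\Y_j^\pm,\qquad\Y_j^+=\Y_j^-\circ P_j^{\omega_{j+1}}.
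\end{equation}
\end{proposition}

\begin{proof}
Introduce actions $\mathbf J=(I,a_N^{\omega_j}/2\pi)$ and angles $\vartheta=(\psi,x)$ by
\begin{equation}\label{aa}
\varphi=\psi+x\,\partial_IJ_2,\qquad\tau=x\,\partial_EJ_2,
\end{equation}
where $J_2$ is viewed as a function of $(I,E)$. On the left strip, $\Z_N$ becomes a symplectic chart $\mathbf A_N(\vartheta,\mathbf J)$, periodic in both angles. Use $J_1^{1/3}$ and $J_2/J_1$ as coordinates on the actions, and fix a large $N_0$. The maps $\mathbf A_{N_0}^{-1}\circ\mathbf A_N$ are close to the identity and analytic at $J_1^{1/3}=0$. They are exact, because the actions are periods of $\lambda$. The Taylor series in $J_1^{1/3}$ of their generating functions stabilize. A Borel--Ritt sum of the limit generates a symplectic chart $\mathbf A\approx\mathbf A_N$, and
\[
H\circ\mathbf A=\mathcal N(\mathbf J)+\mathcal P(\vartheta,\mathbf J),\qquad\mathcal P\text{ flat}.
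\]

The frequency vector $\varpi=\nabla\mathcal N$ equals $(1+O(\e),\,2\pi\e/\omega_j+O(\e^2))$. The argument of $\varpi_2/\varpi_1$ stays away from $0$ and $\pi$. Hence $|\varpi\cdot k|\ge c|\e||k|$ for all $k\in\mathbb Z^2$. So on functions of zero mean, the operator $\mathcal M=\partial_\vartheta(\varpi\cdot\partial_\vartheta)^{-1}$ has norm $O(1/|\e|)$ in the algebra of Fourier series converging absolutely on our domain of angles.

We seek $V=\partial_\vartheta W$ such that $(H\circ\mathbf A)(\vartheta,\mathbf J+V)$ does not depend on $\vartheta$. Letting $\mathcal M$ annihilate constants, this reads
\[
V=-\mathcal M\big(\mathcal N(\mathbf J+V)-\varpi\cdot V+\mathcal P(\vartheta,\mathbf J+V)\big).
\]
For large $a$, the right-hand side is a contraction of the ball $\|V\|\le|\e|^a$. Its fixed point is flat and analytic in $\mathbf J$. So $W$ generates a flat correction of $\mathbf A$, after which $H$ is a function $h(\mathbf J)$.

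Put $I=J_1$, $E=h-I$ and $a_j^{\omega_j}=2\pi J_2$, and return to $(\varphi,\tau)$ by \eqref{aa}. This gives $\Y_j^-$. Let $a_j^{\omega_{j+1}}$ be a Borel--Ritt sum of $\hat a^{\omega_{j+1}}$, and define $\Y_j^+$ by \eqref{per}.
\end{proof}

We write $\pi_j^\gamma=\partial_Ea_j^\gamma$, so that $P_j^\gamma$ moves $s$ by $\pi_j^\gamma$.

\subsection{Transition maps}
The charts solve \eqref{PDE}, so the flow continues them along horizontal lines in $\tau$. A transition between two charts is symplectic, preserves $h$ and commutes with $\D$. It therefore induces an area-preserving \emph{reduced map}
\[
(s,E)\mapsto(s+u,E+v),
\]
where $u,v$ are $2\pi$-periodic in $s$ and depend on the parameter $h$. Two transitions with the same reduced map differ by a translation along $\D$ by a function of $h$. Below we work with reduced maps. We call $\im s$ the \emph{level}, write $\av F$ for the mean in $s$, and put $F^\circ=F-\av F$.

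Each of our transitions $F$ is flat-close to the identity at some level. The period of the closed form $F^*(h\,d\varphi+E\,ds)-(h\,d\varphi+E\,ds)$ is constant and flat, hence zero. Thus
\begin{equation}\label{exact}
\av v=-\av{v\,\partial_su}.
\end{equation}

Put $\ell_0=3\log(1/|h|)$. The \emph{upper gap} is $\ell_0\le\im s\le y_j-\ell_0$, and the \emph{lower gap} is its mirror image. The levels $\pm y_j/2$ are their \emph{middle levels}.

\begin{lemma}\label{L:T}
For $|E|<|h|^2/2$, the transition $T_j=(\Y_j^-)^{-1}\circ\Y_j^+$ is defined on both gaps and commutes with $P_j^{\omega_j}$. For $|\im s|\le3y_j/4$,
\[
T_j-\id=O(e^{-|\im s|})+o^*(1).
\]
On the levels $\pm m\log(1/|h|)+O(1)$, with $m\ge3$ fixed, the Stokes maps are asymptotic expansions of $T_j$.
\end{lemma}

\begin{proof}
Follow a horizontal line with $\ell_0-b\le|\im\tau|\le4y_j/5$ from the centre of either strip to the imaginary axis. It stays at distance $c/|\e|$ from the non-zero points of $\Lambda/\e$. Use $\Z_N$ as local coordinates where $|\tau|\ge|\e|^{-1/2}$, and $\G_N^\pm$ where $|\tau|\le2|\e|^{-1/2}$.

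On the common part, $\Z_N\approx\G_N^\pm$, since both are truncations of $\hat\G$ in the small quantities $\tau^{-1}$, $h\tau^3$, $E\tau^4$. Both maps have Jacobian close to $1$ and derivatives bounded by a fixed power of $1/|\e|$. Both solve \eqref{PDE} up to an error $\approx0$. So $X_H\approx\D$ in these coordinates. The line has length $O(1/|\e|)$, so $\Y_j^\pm$ continues along it and remains $\approx\Z_N$, respectively $\approx\G_N^\pm$.

Thus $T_j-\id$ is flat for $y\ge|\e|^{-1/2}$, and $T_j\approx\sigma_N$ for smaller $y$. For each $N$, apply \eqref{sig} where $y^{a_N}\le1/|\e|$, and the bounds $\sigma_N-\id=O(y^{-k})$ elsewhere. This proves the estimates. In particular, $E$ moves by $O(|h|^3)$, so the composition stays in the domain. Periodicity extends $T_j$ to the rest of the gaps.
\end{proof}

Write $T_j=\id+(u_j,v_j)$. Let $v_{j,n}$ be the coefficient of $e^{-ins}$ in $v_j$, taken on the lower gap if $n>0$ and on the upper gap if $n<0$. By Lemma \ref{L:T},
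\begin{equation}\label{vS}
v_{j,n}\sim S_n.
\end{equation}

Now let $\e\in\Sigma_j'\cap\Sigma_{j+1}'$, and write $\omega=\omega_j$, $\omega'=\omega_{j+1}$. The two left strips meet in a \emph{cell}, slightly smaller than the parallelogram spanned by $-\omega/\e$ and $\omega'/\e$. On it, $B=B_j=(\Y_{j+1}^-)^{-1}\circ\Y_j^-$ is flat-close to the identity. Put
\[
B^\gamma=P_{j+1}^\gamma\circ B\circ P_j^{-\gamma},\qquad B^+=B^{\omega-\omega'}.
\]
By \eqref{per}, on the translated cells we have $B^\omega=(\Y_{j+1}^+)^{-1}\circ\Y_j^-$ and $B^+=(\Y_{j+1}^+)^{-1}\circ\Y_j^+$. Following horizontal lines from one cell to another, we obtain
\begin{align}
B&=T_{j+1}\circ B^\omega&&\text{near the level }y_{j+1}/2,\label{R1}\\
B\circ T_j&=T_{j+1}\circ B^+&&\text{for }\ell_0\le|\im s|\le|\e|^{-1/2}.\label{R2}
\end{align}

\section{Rigidity of the transition maps}\label{S:rig}

\subsection{Flat functions with small jumps}

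\begin{lemma}\label{L:boot}
Cover $0<|\e|\le r$ by finitely many sectors, of which only consecutive ones overlap. Let $V_\rho$, $1\le\rho\le2$, be an increasing family of sets. On the $j$-th sector, let $g_j(\e,x)$ be analytic in $\e$ and flat, uniformly in $x\in V_2$. Put $\|g\|_\rho=\max_j\sup_{V_\rho}|g_j(\e,\cdot)|$.

Let $J_\rho(\e)$ be bounded, non-decreasing in $\rho$, and at least $\sup_{V_\rho}|g_{j+1}-g_j|$ on the overlaps. Suppose that for $\rho'=\rho+|\e|^8\le2$,
\begin{equation}\label{hyp}
J_\rho\le C|\e|^8(\|g\|_{\rho'}+J_{\rho'})+C'e^{-\mu/|\e|}.
\end{equation}
Then $\|g\|_1+J_1=O^*(e^{-\mu/|\e|})$. If $C'=0$, then $\|g\|_1+J_1=O(e^{-c|\e|^{-7}})$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $\chi_j(\arg\e)$ be a partition of unity. For fixed $x\in V_\rho$ and $k\ge0$, the function $F=\e^{-k}\sum\chi_jg_j$ is continuous at $0$, and $|\bar\partial F|\le C|\e|^{-k-1}J_\rho$. Subtracting the Cauchy transform of $\bar\partial F$ and using the maximum principle, we get
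\[
\sup_\e|\e|^{-k}\|g\|_\rho\le Cr^{-k}+C\sup_\e|\e|^{-k-1}J_\rho,
\]
with $C$ independent of $k$.

For arbitrary $\rho<\rho'$, inequality \eqref{hyp} holds with $C$ replaced by $C/(\rho'-\rho)$. Indeed, we may take $C\ge1$, and then this is trivial when $\rho'-\rho<|\e|^8$. So $M_k(\rho)=\sup_\e|\e|^{-k}(\|g\|_\rho+J_\rho)$ satisfies
\[
M_{k+7}(\rho)\le\frac{C}{\rho'-\rho}M_k(\rho')+Cr^{-k-7}+CC'\Big(\frac{k+8}{e\mu}\Big)^{k+8}.
\]
Apply this $m$ times, with $\rho'-\rho=1/m$. If $C'=0$, we get $M_{7m}(1)\le(Cm)^m$, and we choose $m$ to be a small multiple of $|\e|^{-7}$. In general we get $M_k(1)\le Ck^2(k/e\mu)^k$ for large $k=7m$, and we choose $k$ near $\mu/|\e|$.
\end{proof}

\subsection{Comparison of two systems of charts}
We now use the narrower sectors $\Sigma_j$, given by $|\arg(\omega_j/\e)-\pi/2|<\pi/4$. Consecutive ones overlap in an angle $\pi/6$. For an integer $L\ge3$, put
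\[
U_\rho=\{E:|E-h^L|<\rho|h|^L/10\},\qquad\ell=(L+4)\log(1/|h|).
\]
We compare the charts $\Y_j^\pm$ with a second system $\tilde\Y_j^\pm$, and write $\delta F=\tilde F-F$. There are two cases.

\smallskip
\noindent\textbf{Case A.} The second system belongs to a Hamiltonian $\tilde H$ with the same normal form and the same Stokes series as $H$, and $S_{n_0}\ne0$ for some $n_0$.

Choose $L$ so large that the monomial of $S_{n_0}$ of lowest degree in $E$, and then in $h$, dominates on $U_3$. Then $1/v_{j,n_0}=O^*(1)$ on $U_3$, by \eqref{vS}. We replace $\tilde\Y_j^\pm$ by $\tilde\Y_j^\pm\circ G_{f_j^\pm}$, and adjust $\tilde a_j^{\omega_{j+1}}$ to keep \eqref{per}, so as to achieve
\begin{equation}\label{norm}
\delta v_{j,n_0}=0,\qquad\delta u_j(s_j,E)=0,\quad\text{where }s_j=\omega_j/2\e.
\end{equation}
For the first condition, take $\partial_Ef_j^+=(in_0)^{-1}\log(\tilde v_{j,n_0}/v_{j,n_0})$. After this change, define $f_j^-$ by $\partial_Ef_j^-(E+\tilde v_j(s_j,E))=\delta u_j(s_j,E)$; it does not affect $\tilde v_j$. Integrating from $E=h^L$ gives flat analytic functions $f_j^\pm$.

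\smallskip
\noindent\textbf{Case B.} All $S_n$ vanish, $L=3$, and $\tilde\Y_j^\pm=\Y_j^\pm\circ G_E$. Here $G_E$ is the translation $s\mapsto s+1$. Thus $\delta\pi_j^\gamma=0$, and $\delta T_j$, $\delta B$, $\delta B^+$ have zero mean.

\begin{proposition}\label{P:rig}
In both cases, $\tilde B_j=B_j$ and $\tilde\pi_j^\gamma=\pi_j^\gamma$ for $E\in U_1$.
\end{proposition}

\begin{proof}
Let $g_j$ consist of $\delta\pi_j^{\omega_0}$, $\delta\pi_j^{\omega_1}$ and the restrictions of $\delta T_j$ to the two bands $|\im s\mp\ell|<\rho$, for $E\in U_\rho$. In the variables $E/h^L$ and $e^{\pm is}/h^{L+4}$, these domains do not depend on $\e$. By Lemma \ref{L:T}, $g_j$ is flat.

On $\Sigma_j\cap\Sigma_{j+1}$, let $J_\rho$ be the larger of $\sup|g_{j+1}-g_j|$ and the supremum of $|\delta B|$ over
\begin{equation}\label{band}
E\in U_\rho,\qquad y_{j+1}/2-\im\pi_j^\omega-\rho<\im s<y_{j+1}/2+\rho.
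\end{equation}
Elsewhere put $J_\rho=0$. On the overlap, $y_j$ and $y_{j+1}$ lie between $0.7|\omega/\e|$ and $|\omega/\e|$. So $B$ is defined on \eqref{band}. This band contains the levels $0$ and $y_{j+1}-y_j$, at distance at least $c/|\e|$ from its edges.

Put $\rho'=\rho+|\e|^8$ and $\Delta=\|g\|_{\rho'}+J_{\rho'}$. We claim that
\begin{equation}\label{claim}
J_\rho=o^*(\Delta).
\end{equation}
Each estimate below reduces $\rho'$ by a fixed fraction of $|\e|^8$. Cauchy estimates therefore cost only a power of $|\e|$. Compositions are legitimate because $T_j$ and $\tilde T_j$ move points by $O(|h|^{L+4})$, which is much less than $|\e|^8|h|^L$. We repeatedly use the identity
\[
\delta(F\circ G)=(\delta F)\circ\tilde G+(F\circ\tilde G-F\circ G).
\]

\smallskip
\textbf{Step 1: the middle levels.} Let $i=j$ or $j+1$. Since $T_i$ commutes with $P_i^{\omega_i}$, and $\tilde T_i$ with $\tilde P_i^{\omega_i}$, the bound at level $-\ell$ gives $\delta T_i=O^*(\Delta)$ at level $\im\pi_i^{\omega_i}-\ell$. By the maximum principle, this holds at all levels from $\ell$ up to that one. Fourier coefficients decay exponentially away from the edges. Hence $(\delta T_i)^\circ=o^*(\Delta)$ near the level $y_i/2$.

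There $u_i,v_i,\tilde u_i,\tilde v_i$ are flat, so \eqref{exact} gives $\av{\delta v_i}=o^*(\Delta)$. Also $\av{\delta u_i}=o^*(\Delta)$, by \eqref{norm} in Case A and trivially in Case B. Thus
\begin{equation}\label{mid}
\delta T_i=o^*(\Delta)\quad\text{near the level }y_i/2.
\end{equation}

\smallskip
\textbf{Step 2: the cell.} Write $\delta B=(\beta_1,\beta_2)$ and $d^\gamma=\delta\pi_{j+1}^\gamma-\delta\pi_j^\gamma$. Since $B-\id$, $\tilde B-\id$ and the $\delta\pi_i^\gamma$ are flat,
\begin{equation}\label{lin}
\delta B^\gamma=\big(d^\gamma+\beta_1'+(\partial_E\pi_{j+1}^\gamma)\beta_2',\ \beta_2'\big)+o^*(\Delta),\qquad\beta'=\beta(s-\pi_j^\gamma,E).
\end{equation}
By \eqref{R1} and \eqref{mid}, $\delta B-\delta B^\omega=o^*(\Delta)$ near the upper edge of \eqref{band}. For $m\ne0$,
\begin{equation}\label{div}
|1-e^{-im\pi_j^\omega}|\ge\tfrac12\max\big(1,|e^{-im\pi_j^\omega}|\big).
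\end{equation}
Comparing Fourier coefficients in the second component, we get $\beta_2^\circ=o^*(\Delta)$ on both edges of \eqref{band}, hence on the whole band. By \eqref{exact}, $\av{\beta_2}=o^*(\Delta)$. The first component now gives $\beta_1^\circ=o^*(\Delta)$ and $d^\omega=o^*(\Delta)$.

Let $\beta^-(E)$ and $\beta^+(E)$ be the means of the first components of $\delta B$ and $\delta B^+$. By \eqref{lin}, up to $o^*(\Delta)$ we have near the levels $\pm\ell$
\begin{equation}\label{beta}
\delta B=(\beta^-,0),\qquad\delta B^+=(\beta^+,0),\qquad\beta^+-\beta^-=d^{\omega-\omega'}.
\end{equation}

\smallskip
\textbf{Step 3: the levels $\pm\ell$.} Subtracting the relations \eqref{R2} for the two systems gives
\begin{equation}\label{jump}
\delta T_j+\big(\beta^-(E+\tilde v_j),0\big)=\delta T_{j+1}+\beta^+\,\partial_sT_{j+1}+o^*(\Delta).
\end{equation}
In Case B, $\beta^\pm=0$. In Case A, take the coefficient of $e^{-in_0s}$ in the second component, on the band where $v_{j,n_0}$ is defined. By \eqref{norm}, $\beta^+v_{j+1,n_0}=o^*(\Delta)$. Hence $\beta^+=o^*(\Delta)$.

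Next take the mean of the first component on the upper band. The mean of each term does not depend on the level, so it can be computed at the middle level of the corresponding gap. There $\tilde v_j$ is flat and \eqref{mid} holds. This gives $\beta^-=o^*(\Delta)$.

In both cases, \eqref{beta} and \eqref{jump} now show that $\delta B$, $d^{\omega-\omega'}$ and $\delta T_{j+1}-\delta T_j$ are $o^*(\Delta)$. As $\omega$ and $\omega-\omega'$ generate $\Lambda$, this proves \eqref{claim}.

\smallskip
Lemma \ref{L:boot} applies with $C'=0$. So $\delta\pi_j^\gamma$, and $\delta B_j$ for $|\im s|<1$, are $O(e^{-c|\e|^{-7}})$. For fixed $s$ and $E/h^L$, they are analytic on a sector of opening at least $\pi/6>\pi/7$. By the Phragm\'en--Lindel\"of theorem they vanish.
\end{proof}

\section{Proof of Theorems \ref{T:class} and \ref{T:int}}\label{S:proof}

Let $t_*=(\omega_0+\omega_1)/3$. Each cell contains a point of $(t_*+\Lambda)/\e$. For a fixed $N$, large compared with $L$, define
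\[
\phi(\e,\varphi,t,\nu)=\Z_N\big(\varphi,\,t/\e,\,\e^3,\,\e^{3L}(1+\nu)\big)
\]
for $(\varphi,t,\nu)$ near $(0,t_*,0)$. This map is analytic at $\e=0$, vanishes there, and has generic rank $4$. After a change of $\e$ which is the identity to high order, $H\circ\phi=\e^3$.

For $\e\in\Sigma_j$, the map $\phi$ takes values in the image of $\Y_j^-$ with $E\in U_1$. There is one branch of $(\Y_j^-)^{-1}\circ\phi$ for each point of $(t_*+\Lambda)/\e$ in the left strip. These branches differ by powers of $P_j^{\omega_j}$.

\begin{proof}[Proof of Theorem \ref{T:int}]
If $H$ is integrable, Zung's theorem lets us assume that $H=I+K$, with $K$ analytic and rotation-invariant. By Lemma \ref{L:gauge}, some normalizing map has $\hat\G=Z_K$. This series converges, so $\G^+=\G^-$ and all $S_n$ vanish.

Conversely, suppose that all $S_n$ vanish. By Proposition \ref{P:rig} in Case B, $B_j$ commutes with $s\mapsto s+1$. Its displacement is also $2\pi$-periodic, so it does not depend on $s$. By \eqref{exact}, $B_j$ preserves $E$. Hence the functions $E\circ(\Y_j^-)^{-1}\circ\phi$ agree on the overlaps. They define a bounded analytic function for $\e\ne0$, with asymptotic expansion $K^\sharp\circ\hat\Phi^{-1}\circ\phi$. So this series converges. By Gabrielov's theorem, $K^\sharp\circ\hat\Phi^{-1}$ converges. It is a first integral independent of $H$.
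\end{proof}

\begin{proof}[Proof of Theorem \ref{T:class}]
Necessity follows from Theorem \ref{T:stokes}. For sufficiency, suppose first that all $S_n$ vanish. Then both Hamiltonians are integrable. As above, we may assume that they are rotation-invariant, and choose normalizing maps for which $\hat\G$ and $\hat{\tilde\G}$ converge. The formal conjugacy $\hat\Psi=\hat{\tilde\Phi}\circ\hat\Phi^{-1}$ satisfies $\hat\Psi\circ\hat\G=\hat{\tilde\G}$. As a map of $(\varphi,\tau^{-1},h\tau^3,E\tau^4)$, $\hat\G$ has generic rank $4$. So $\hat\Psi$ converges.

Otherwise, choose the normalizing maps so that $\tilde S_n=S_n$, and define $\hat\Psi$ in the same way. We are in Case A. Choose a branch of
\[
\Psi_j=\tilde\Y_j^-\circ(\Y_j^-)^{-1}\circ\phi.
\]
By Proposition \ref{P:charts}, $\Psi_j\sim\hat\Psi\circ\phi$ on $\Sigma_j$. By Proposition \ref{P:rig}, the pairs $P_j^{\omega_j},\tilde P_j^{\omega_j}$ and $B_j,\tilde B_j$ have the same reduced maps. So, writing $F^t$ for the flow of $\tilde H$, we have on the overlaps
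\[
\Psi_{j+1}=F^{\gamma_j(\e)}\circ\Psi_j,\qquad\gamma_j\text{ flat}.
\]
By the Cauchy--Heine theorem, $\gamma_j=c_j-c_{j+1}$ on slightly smaller sectors, where the $c_j$ have a common asymptotic expansion $\hat c(\e)$ with $\hat c(0)=0$. The maps $F^{c_j}\circ\Psi_j$ glue to a bounded analytic map. Hence $\hat G(x,\e)=F^{\hat c(\e)}(\hat\Psi(x))$ converges after the substitution $x=\phi$.

The germ $\mathcal X=\{(x,\e):H(x)=\e^3\}$ is an isolated hypersurface singularity of dimension $4$, so it is irreducible. By Gabrielov's theorem, $\hat G$ converges on $\mathcal X$. So does $\hat G(x,\zeta\e)$ for $\zeta=e^{2\pi i/3}$.

Restrict both maps to a curve $\e\mapsto(\phi(\e,\varphi,t,\nu),\e)$ in $\mathcal X$. We obtain convergent curves $G_1,G_2$ with $G_2=F^{\hat d}(G_1)$, where $\hat d=\hat c(\zeta\e)-\hat c(\e)$. Write $G_1=\e^k(\xi+O(\e))$ with $\xi\ne0$. The equation $\e^{-k}(F^d(G_1)-G_2)=0$ is analytic in $(d,\e)$. Its derivative in $d$ at the origin is $DX_{\tilde H}(0)\xi\ne0$. So $\hat d$ converges, by the implicit function theorem.

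It follows that $\hat c(\e)=\hat c_0(\e^3)+c(\e)$, with $c$ convergent. The formal map $\Psi=F^{\hat c_0(H)}\circ\hat\Psi$ is symplectic, being $\hat\Psi$ followed by the time-one map of a function of $\tilde H$. It satisfies $\tilde H\circ\Psi=H$, and $\Psi\circ\phi$ converges. By Gabrielov's theorem once more, $\Psi$ converges.
\end{proof}

\section{Proof of Theorem \ref{T:nf}}\label{S:nf}

We take $L=3$ and use the sectors $\Sigma_j'$. The plan is to compute the failure of the exact periods $\pi_j^{\omega_j}$ to be additive, and to see that it is incompatible with convergence.

\smallskip
\textbf{Step 1: an estimate on a cell.} Let $(k,\gamma)$ be $(j-1,\omega_{j-1})$ or $(j+1,-\omega_{j+1})$. Let $B$ be $(\Y_j^-)^{-1}\circ\Y_{j-1}^-$ or $(\Y_j^-)^{-1}\circ\Y_{j+1}^+$, respectively. As in \eqref{R1}, near the level $y_j/2$ we have
\begin{equation}\label{flat}
B=T_j\circ B^\flat,\qquad B^\flat=P_j^\gamma\circ B\circ P_k^{-\gamma}.
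\end{equation}
Write $T_j=\id+t$ with $t=(u,v)$, $B=\id+\beta$ and $B^\flat=\id+\beta^\flat$. Suppose that $v^\circ=O^*(Q)$ near this level. By \eqref{exact} and preservation of area,
\begin{equation}\label{uv}
\av v=o^*(Q),\qquad\partial_su=-\partial_Ev^\circ+o^*(Q).
\end{equation}
So $t^\circ=O^*(Q)$.

Fix $E$, and let $\|\beta^\circ\|$ be the sum of the moduli of the Fourier terms of $\beta^\circ$ at the two levels $y_j/2$ and $y_j/2-\im\pi_k^\gamma$. Since $t$ and $\beta$ are flat, the non-constant part of \eqref{flat} reads
\[
\beta^\circ-DP_j^\gamma\,\beta^\circ(s-\pi_k^\gamma,E)=O^*(Q)+o^*(\|\beta^\circ\|).
\]
The matrix $DP_j^\gamma$ is unipotent and $O^*(1)$. By \eqref{div}, applied to $\pi_k^\gamma$, we can solve for $\beta^\circ$ and absorb the last term. Together with \eqref{exact}, this gives
\begin{equation}\label{Q}
\beta^\circ=O^*(Q),\qquad\av{\beta_2}=O^*(Q^2)
\end{equation}
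between the two levels.

\smallskip
\textbf{Step 2: the harmonics $0<|m|<n$.} Fix a small $\alpha>0$ with $n\cos2\alpha>n-1$. Cover the punctured disc by the sectors
\[
\pi/6+\alpha<\arg(\omega_j/\e)<\pi/2+2\alpha.
\]
Let $g_j=(v_{j,m})_{0<|m|<n}$ on $U_\rho$. It is flat by \eqref{vS}. On an overlap, let $\Delta$ bound $g_j$ and $g_{j+1}$ on $U_{\rho'}$, where $\rho'=\rho+|\e|^8$.

The function $v_{j+1}$ is bounded on the gaps and invariant under $P_{j+1}^{\omega_{j+1}}$. So Step 1 applies to $T_{j+1}$ and $B_j$, with
\[
Q=e^{-ny_{j+1}/2}+e^{-y_{j+1}/2}\Delta.
\]
Here $y_{j+1}\ge|\omega_0/\e|\cos2\alpha$ and $y_j-y_{j+1}/2\ge c/|\e|$. So the band in \eqref{Q} contains the levels $0$ and $y_{j+1}-y_j$, at distance at least $c/|\e|$ from its edges. Thus, near the levels $\pm\ell$, the maps $B_j$ and $B_j^+$ are flat shears up to $O^*(Q)$. The $E$-component of \eqref{R2} then gives
\[
v_{j,m}=(1+o^*(1))\,v_{j+1,m}+O^*(Q).
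\]
By Lemma \ref{L:boot}, $g_j=O^*(e^{-\mu/|\e|})$ for every $\mu<\frac n2|\omega_0|\cos2\alpha$. We choose such a $\mu$ with $\mu>\frac{n-1}2|\omega_0|$.

\smallskip
\textbf{Step 3: the defect of the periods.} Let $\mathcal L_j$ be the ray on which $\omega_j/\e\in i\mathbb R_+$. On it, put $Q=e^{-n|\omega_0/\e|/2}$. By Step 2 and \eqref{uv}, near the level $y_j/2$ we have $t^\circ=t_++t_-+o^*(Q)$, where
\[
t_\pm=(u_\pm,v_\pm)=(\partial_EW_\pm,-\partial_sW_\pm),
\]
\[
W_+=\tfrac in\,v_{j,-n}\,e^{ins},\qquad W_-=-\tfrac in\,v_{j,n}\,e^{-in(s-\pi_j^{\omega_j})}.
\]
Composing $B$ on the right with a flat shear preserves \eqref{flat}. So we may assume that $\av{\beta_1}=0$.

Take $\gamma=\omega_{j-1}$, so that the level $y_j/2$ is the upper edge of the band in \eqref{Q}. On this edge, the positive harmonics of $\beta$ are $o^*(Q)$. On the lower edge, the negative harmonics are $o^*(Q)$, and so the same holds for the negative harmonics of $\beta^\flat$. The equation $\beta=\beta^\flat+t\circ B^\flat$ therefore gives
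\[
(\beta^\flat)^\circ=-t_++o^*(Q).
\]
A product of two harmonics of the same sign has zero mean. Hence $\av{\beta_2}$ and $\av{\beta_2^2}$ are $o^*(Q^2)$, and $\av{\beta_1^\flat}=\pi_j^\gamma-\pi_k^\gamma+o^*(Q^2)$. The mean of the first component of the same equation is then
\[
\pi_k^\gamma-\pi_j^\gamma=\av u-Du_-\cdot t_++o^*(Q^2).
\]
For $\gamma=-\omega_{j+1}$ the two edges are exchanged, and the same formula holds with $+$ and $-$ exchanged. Subtract the two formulas, and use
\[
Du_+\cdot t_--Du_-\cdot t_+=in\,\partial_E^2(W_+W_-).
\]
On $\mathcal L_j$ we obtain
\begin{equation}\label{defect}
D_j:=\pi_{j-1}^{\omega_{j-1}}+\pi_{j+1}^{\omega_{j+1}}-\pi_j^{\omega_j}
=\tfrac in\,\partial_E^2\big(v_{j,n}v_{j,-n}\,e^{in\pi_j^{\omega_j}}\big)+o^*(Q^2).
\end{equation}
For fixed $E/h^3$, the function $e^{-in\omega_j/\e}D_j$ thus has an asymptotic Laurent expansion $\hat d_j$ in $\e$.

These expansions are not all identically zero. Indeed, the coefficient of $\wp$ in \eqref{wp} is an analytic function of the periods. So some period $\omega_j$ has a derivative $c\ne0$ with respect to $\nu$ at $\nu=0$. Put $E=\e^5x$. The lowest term in $\e$ of $S_nS_{-n}\exp\big(in(\hat\pi^{\omega_j}-\hat\pi^{\omega_j}|_{E=0})\big)$ is a non-zero polynomial in $x$ times $e^{incx}$. Its second derivative in $x$ is not zero. We fix a value of $E/h^3$ for which some $\hat d_j\ne0$.

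\smallskip
\textbf{Step 4: divergence.} Suppose that $H^\sharp$ converges, so that the $\hat\pi^\gamma$ converge. On the closed sector between $\mathcal L_j$ and $\mathcal L_{j+1}$, define a flat function $f_j$ with values in $\operatorname{Hom}(\Lambda,\C)$ by
\[
f_j(\omega_i)=\pi_i^{\omega_i}-\hat\pi^{\omega_i},\qquad i=j,j+1.
\]
On $\mathcal L_j$ we have $f_j-f_{j-1}=D_jl_j$, where $l_j(\omega_j)=0$ and $l_j(\omega_{j+1})=1$. Apply Cauchy's theorem to $\e^{-k-1}f_j$ on each sector of radius $r$, and add the results:
\[
\sum_jl_j\int_{\mathcal L_j\cap\{|\e|<r\}}D_j\,\e^{-k-1}\,d\e=O(r^{-k}).
\]
Let $k_0$ be the least order of the $\hat d_j$, and let $c_j$ be the coefficient of $\e^{k_0}$ in $\hat d_j$. As $k\to\infty$, the $j$-th integral equals
\[
(c_j+o(1))\,(k-k_0-1)!\,(-in\omega_j)^{k_0-k}.
\]
Hence $\sum_jc_jl_j\,e^{i\pi j(k_0-k)/3}\to0$. This sequence is periodic in $k$, so it vanishes. Then all $c_j$ vanish, a contradiction. Thus $H^\sharp$ diverges.

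\smallskip
Item (1) follows from \eqref{KJ}. For item (2), take a real normalizing map. Complex conjugation exchanges the two Stokes maps, up to the shift $\varphi\mapsto\varphi+\pi$ when $\kappa$ is imaginary. So $S_{-m}=\pm\overline{S_m}$ for all $m$, and the condition $S_nS_{-n}\ne0$ holds whenever $H$ is not integrable. If $H^\sharp$ converges, $H$ is therefore integrable. The Stokes series of both $H$ and $H^\sharp$ then vanish, and Theorem \ref{T:class} shows that they are conjugate. \qed

\end{document}
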